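\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\Qq}{\mathbb Q(q)}
\newcommand{\A}{\mathcal A}
\newcommand{\Ai}{\mathbf A_\infty}
\newcommand{\U}{\mathbf U}
\newcommand{\UA}{{}_{\A}\dot{\mathbf U}}
\newcommand{\aL}{{}_{\A}L}
\newcommand{\aM}{{}_{\A}M}
\newcommand{\Sk}{\operatorname{Sk}}
\newcommand{\aSk}{{}_{\A}\!\operatorname{Sk}}
\newcommand{\Web}{\operatorname{Web}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\rot}{\operatorname{rot}}
\newcommand{\gl}{\operatorname{gl}}
\newcommand{\B}{\mathbf B}
\newcommand{\mL}{\mathcal L}
\newcommand{\la}{\lambda}
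\newcommand{\La}{\Lambda}
\newcommand{\ep}{\varepsilon}
\newcommand{\ula}{\underline{\lambda}}
\newcommand{\ov}{\overline}

\begin{document}

\title{Canonical bases in skein algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every semisimple group and every oriented surface with boundary, we construct an integral basis of the skein algebra which is permuted by the mapping class group. It extends Lusztig's dual canonical basis of tensor invariants from the disc to surfaces.
\end{abstract}

\subjclass[2020]{Primary 17B37. Secondary 57K31, 20G42}
\maketitle

\section{Introduction}

The invariants in a tensor product of simple modules over a quantum group have a dual canonical basis, and Lusztig \cite[Chapter 28]{Lu93} showed that cyclic permutations of the factors preserve it. In topological terms, the skein module of a disc with marked boundary points has a basis respected by the symmetries of the disc. Every oriented surface $\Sigma$ has a skein module, which in the absence of marked points is an algebra quantizing the $G$-character variety of $\Sigma$. Bases preserved by the mapping class group are known for $G=SL_2$ \cite{Pr99,Th14} and in rank two \cite{Ku96,SW07}, where reduced diagrams can be listed. Fock, Goncharov and Shen \cite{FG06,GS15} conjectured that character varieties have canonical bases with this symmetry for all $G$. To our knowledge, no such basis was known for the skein algebra of a general surface in rank three or more.

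In this paper we construct one for {\em every} semisimple group $G$ and {\em every} compact oriented surface with nonempty boundary (Theorem~\ref{th:CB}). Like Lusztig's basis, it is characterized by integrality, bar invariance and a congruence at $q=\infty$. Its structure constants are Laurent polynomials over $\Z$, and at $q=1$ it gives a basis of functions on the character variety. For $G=SL_n$ it is a basis of the module of webs on $\Sigma$ over $\Z[q,q^{-1}]$, which is therefore free (Theorem~\ref{th:web}).

Several constructions are available in higher rank. Goncharov and Shen \cite{GS15} attached a basis of the classical ring to each ideal triangulation. The stated skein algebras of L\^e and Sikora \cite{LS24} have bases depending on a system of arcs, and Cremaschi and Douglas \cite{CD24} gave a web basis for the annulus. Theta functions \cite{GHKK18,DM21} provide invariant bases for the cluster quantizations of \cite{GS19}. To transfer them to skein algebras one needs a comparison of the two quantizations which, as far as we know, has not been established in general. Moreover, the usual cluster arguments exclude once-punctured surfaces. We use no cluster structure and need no such exclusion, but we obtain no positivity.

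Cutting $\Sigma$ into discs and placing Lusztig's basis in each disc produces a basis of spin networks. It depends on the cuts, and it is not integral, because the tensor $c$ which rejoins a cut has denominators. Bao and Wang \cite{BW16} faced a similar obstacle, the non-integrality of the quasi-$\mathcal R$-matrix in Kac-Moody type. Their remedy was {\em approximate cyclicity}: the integral form of $M\otimes L(\la)$ is generated by the vectors $m\otimes\eta_\la$, and on these the offending operator does nothing. Two steps of our proof resemble this idea. Testing invariant forms on the vectors $m\otimes \eta_\la$ shows that a change of cuts permutes the spin networks at $q=\infty$. An analogue with $c$ in the role of $\eta_\la$ shows that a change of cuts preserves a natural integral form. A triangular correction of the spin networks then removes all dependence on the cuts.

\section{Canonical bases in skein modules}

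Our conventions are those of \cite{Lu93}, with $q$ in place of $v$. Let $G$ be a connected semisimple complex group with character lattice $X$, and let $\U$ be its quantum group over $\Qq$, with antipode $S$ and
$$
\Delta(E_i)=E_i\otimes 1+\tilde K_i\otimes E_i,\qquad \Delta(F_i)=F_i\otimes \tilde K_i^{-1}+1\otimes F_i .
$$
The invariant form on $X$ is normalized by $q_i=q^{(\alpha_i,\alpha_i)/2}$. Put $\A=\Z[q,q^{-1}]$, and let $\Ai\subset\Qq$ be the local ring at $q=\infty$. Modules are finite-dimensional with weights in $X$. A {\em lattice} is a free $\A$-form of a module which is stable under the integral modified quantum group $\UA$. For $\la\in X^+$ put $\la^*=-w_0\la$. Let $\eta_\la$ and $\xi_\la$ be the highest and lowest canonical basis vectors of the simple module $L(\la)$. A {\em Weyl filtration} of a lattice is a filtration whose quotients have the form $\aL(\la)$.

We need two facts about based modules $(M,B)$.
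\begin{enumerate}
\item[(a)] A tensor product of based modules is based, in an associative way. Its bar involution is $\Psi=\Theta\circ(\ov{\phantom{r}}\otimes\ov{\phantom{r}})$, and its basis vectors $b\diamondsuit b'$ span $\aM\otimes\aM'$ and are congruent to $b\otimes b'$ at $q=\infty$ \cite[27.3]{Lu93}. Here $\Theta$ lies in a completion of ${}_\A\U^-\otimes{}_\A\U^+$, has constant term $1$, and satisfies $\Theta^{-1}=\ov\Theta$ \cite[4.1.2, 4.1.3, 24.1.6]{Lu93}. In particular $b\diamondsuit\eta_\la=b\otimes\eta_\la$ and $\xi_\la\diamondsuit b=\xi_\la\otimes b$.
\item[(b)] The sums of isotypic components $M[\ge\mu]$ and $M[>\mu]$ are spanned by subsets of $B$. Their quotient is, as a based module, a direct sum of copies of $L(\mu)$ \cite[27.1.7, 27.1.8]{Lu93}.
\end{enumerate}
The bases of the summands in (b) are the connected components of the crystal $B$ of type $\mu$. By (a) and (b), a tensor product of lattices with Weyl filtrations has a Weyl filtration.

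\subsection{Invariant forms}

Put $H(M)=\Hom_\U(M,\Qq)$. If $M$ is based, then by (b) the coordinate functions of the components of type $0$ form a basis of $H(M)$, the {\em dual canonical basis}. It is fixed by the involution $\bar f(m)=\ov{f(\bar m)}$. Its $\A$-span consists of the forms taking values in $\A$ on $\aM$.

The following is the approximate cyclicity lemma of Bao and Wang, together with its mirror image.

\begin{lem}[{\cite[Lemma 2.3]{BW16}}]\label{lem:BW}
Let $M$ be a based module. The lattice $\aM\otimes\aL(\la)$ is generated over $\UA$ by $\aM\otimes\eta_\la$, and $\aL(\la)\otimes\aM$ is generated by $\xi_\la\otimes\aM$.
\end{lem}

Let $\ep_\la\in H(L(\la^*)\otimes L(\la))$ be normalized by $\ep_\la(\xi_{\la^*}\otimes\eta_\la)=1$. For a component $C\subset B$ of type $\mu$, let $p_C:M\to L(\mu)$ be the unique homomorphism which induces on $M[\ge\mu]/M[>\mu]$ the projection to the summand with basis $C$.

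\begin{lem}\label{lem:pC}
Let $(M,B)$ be a based module, and let $C$ run over its components of type $\la^*$.
\begin{enumerate}
\item The dual canonical basis of $H(M\otimes L(\la))$ consists of the forms $\ep_\la\circ(p_C\otimes1)$. That of $H(L(\la)\otimes M)$ consists of the forms $\ep_{\la^*}\circ(1\otimes p_C)$.
\item The map $p_C$ commutes with the bar involutions and has matrix entries in $\Ai$. At $q=\infty$ it maps $C$ bijectively to the basis of $L(\la^*)$ and kills $B\setminus C$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $f$ be a dual canonical basis vector of $H(M\otimes L(\la))$, and write $f=\ep_\la\circ(p\otimes1)$ with $p\in\Hom_\U(M,L(\la^*))$. By Lemma~\ref{lem:BW}, $f$ does not vanish on $M\otimes\eta_\la$. The vectors $b\otimes\eta_\la$ belong to the basis of the tensor product, so $f$ is the coordinate function of one of them. For this $b$ and all $m\in M$,
\begin{equation}\label{eq:coef}
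\text{the $\xi_{\la^*}$-coordinate of $p(m)$}\;=\;f(m\otimes\eta_\la)\;=\;\text{the $b$-coordinate of $m$}.
\end{equation}
Write $p=\sum a_Cp_C$, and take for $m$ the lowest element of $C$. We find that $a_C=1$ if this element is $b$, and $a_C=0$ otherwise. Hence $p=p_C$ for one $C$. Every $C$ occurs, by comparing dimensions. The other half of (1) is symmetric.

The homomorphisms $p_C$ and $\ov{\phantom{r}}\circ p_C\circ\ov{\phantom{r}}$ agree on $M[\ge\la^*]$, so they are equal. By the uniqueness of crystal bases \cite[Theorem 3]{Ka91}, there is a decomposition $M\cong\bigoplus L(\mu)$ matching the $\Ai$-spans of the bases, and matching the bases at $q=\infty$. The map $p_C$ is a linear combination of the projections to the summands $L(\la^*)$. By \eqref{eq:coef} the coefficients are the $b$-coordinates of the lowest vectors of these summands. They lie in $\Ai$, and at $q=\infty$ they equal $1$ for the summand corresponding to $C$ and $0$ for the others. This gives (2).
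\end{proof}

Let $\kappa$ act on vectors of weight $\zeta$ by $\kappa(\zeta)=(-1)^{\langle2\rho^\vee,\zeta\rangle}q^{-(2\rho,\zeta)}$. It is grouplike and $S^2(u)=\kappa u\kappa^{-1}$. Thus it defines a pivotal structure on the category of modules, with rotation maps
$$
\rot:H(M\otimes N)\longrightarrow H(N\otimes M),\qquad (\rot f)(n\otimes m)=f(m\otimes\kappa n).
$$
We use this pivotal structure throughout. For $SL_2$ it is the one underlying the Kauffman bracket; cf. \cite{ST09}. The next lemma is due to Lusztig \cite[28.2]{Lu93}, and we include a proof to fix the signs.

\begin{lem}\label{lem:rot}
We have $\rot\ep_\la=\ep_{\la^*}$. For a based module $M$, the map $\rot$ takes the dual canonical basis of $H(M\otimes L(\la))$ to that of $H(L(\la)\otimes M)$.
\end{lem}

\begin{proof}
Let $x_w\in L(\la)$ and $y_w\in L(\la^*)$ be the canonical basis vectors of weights $w\la$ and $-w\la$. If $s_iw>w$ and $a=\langle\alpha_i^\vee,w\la\rangle$, then $x_{s_iw}=F_i^{(a)}x_w$ and $y_w=F_i^{(a)}y_{s_iw}$. Invariance under $F_i$, applied $a$ times, gives
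$$
\ep_{\la^*}(x_w\otimes y_w)=(-q_i^{-1})^a\,\ep_{\la^*}(x_{s_iw}\otimes y_{s_iw}).
$$
Following a reduced word for $w_0$ we get $\ep_{\la^*}(\eta_\la\otimes\xi_{\la^*})=\kappa(\la)$. This is also the value of $\rot\ep_\la$, which proves the first claim. The second follows by Lemma~\ref{lem:pC}(1).
\end{proof}

Let $c_\la\in L(\la)\otimes L(\la^*)$ be the invariant vector inverse to $\ep_\la$, so that $(\ep_\la\otimes1)(y\otimes c_\la)=y$. Its component of biweight $(\la,-\la)$ is $\eta_\la\otimes\xi_{\la^*}$. By Lemma~\ref{lem:rot},
\begin{equation}\label{eq:flip}
c_{\la^*}=\operatorname{flip}\big((\kappa^{-1}\otimes1)c_\la\big).
\end{equation}
For based modules $M$ and $N$, define the gluing map
$$
\gl:\bigoplus_{\la\in X^+}H(M\otimes L(\la))\otimes H(L(\la^*)\otimes N)\longrightarrow H(M\otimes N)
$$
by $\gl(f\otimes g)(m\otimes n)=(f\otimes g)(m\otimes c_\la\otimes n)$.

\begin{prop}\label{prop:glue}
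The map $\gl$ is an isomorphism commuting with the bar involutions. Its matrix in the dual canonical bases has entries in $\Ai$ and is a permutation matrix at $q=\infty$.
\end{prop}

\begin{proof}
Let $f=\ep_\la\circ(p_C\otimes1)$ and let $g$ be a dual canonical basis vector. Then $\gl(f\otimes g)=g\circ(p_C\otimes1)$. The map $p_C\otimes1$ commutes with $\Theta$, hence with $\Psi$ by Lemma~\ref{lem:pC}(2). So $\gl(f\otimes g)$ is bar invariant.

By the same lemma and (a), the values of $\gl(f\otimes g)$ on the basis of $M\otimes N$ lie in $\Ai$. At $q=\infty$ it is the coordinate function of a single vector $b\diamondsuit b'$ with $b\in C$, and this vector determines both $C$ and $g$. The source and target of $\gl$ have equal dimensions by semisimplicity, so we obtain a permutation matrix.
\end{proof}

\subsection{Approximate cyclicity along an edge}

In general $c_\la$ does not lie in $\aL(\la)\otimes\aL(\la^*)$. We therefore use the lattice which these vectors jointly generate. Let $\La\subset X^+$ be finite and {\em saturated}, meaning closed downward in the dominance order. Put
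$$
c=(c_\la)_{\la\in\La},\qquad D_\La=(\UA\otimes1)\,c\ \subset\ \bigoplus_{\la\in\La}L(\la)\otimes L(\la^*).
$$
Only finitely many weights occur, so $c\in D_\La$. For the same reason, all coproducts below act through finite sums. Since $(1\otimes u)c=(S(u)\otimes1)c$, the module $D_\La$ is stable under $\UA\otimes\UA$. Let $R=\Qq\cap\Z((q^{-1}))$.

\begin{lem}\label{lem:D}
\begin{enumerate}
\item If $\la$ is maximal in $\La$, there is an exact sequence
$$0\longrightarrow\aL(\la)\otimes\aL(\la^*)\longrightarrow D_\La\longrightarrow D_{\La\setminus\{\la\}}\longrightarrow0.$$
\item The $R$-span of $D_\La$ equals the $R$-span of $\bigoplus_{\la\in\La}\aL(\la)\otimes\aL(\la^*)$.
\item Let $P$ be a lattice, and let $\UA$ act on $P\otimes D_\La$ through $P$ and the first tensor factor of $D_\La$. Then $P\otimes D_\La$ is generated by $P\otimes c$.
\end{enumerate}
\end{lem}

\begin{proof}
Use $\ep_\la$ to identify $L(\la)\otimes L(\la^*)$ with $\End L(\la)$. Then $c_\la$ is the identity, and $D_\La$ is the image of $\UA$ in $\bigoplus_{\la\in\La}\End L(\la)$. By the refined Peter--Weyl theorem (\cite[Chapter 29]{Lu93}; see also \cite{Do03}), the kernel of $D_\La\to D_{\La\setminus\{\la\}}$ is the two-sided ideal generated by $\mathbf 1_\la$. Since $\la$ is maximal, $(\mathbf 1_\la\otimes1)c=\eta_\la\otimes\xi_{\la^*}$. This proves (1).

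The same ideal is spanned by the operators $z\mapsto(y,z)x$ with $x,y\in\aL(\la)$, where $(\ ,\ )$ is the contravariant form. The Gram determinant of the canonical basis lies in $1+q^{-1}\Z[q^{-1}]$ \cite[19.3.3]{Lu93}, so it is a unit of $R$. Hence the $R$-span of the ideal contains every endomorphism of $\aL(\la)$. In particular it contains the $\la$-component of every element of $D_\La$. Now (2) follows from (1) by induction on $|\La|$.

The coproduct and $S^{\pm1}$ are defined over $\A$. So (3) follows from the identity
\[
m\otimes(u\otimes1)c=\sum u_{(2)}\cdot\big(S^{-1}(u_{(1)})m\otimes c\big).\qedhere
\]
\end{proof}

We also record a standard property of Weyl filtrations.

\begin{lem}\label{lem:ext}
Let $P'\subset P$ be lattices such that $P/P'$ has a Weyl filtration. Then every invariant form $P'\to\A$ extends to an invariant form $P\to\A$.
\end{lem}

\begin{proof}
We may assume $P/P'=\aL(\la)$. Pushing out along the given form yields a sequence $0\to\A\to E\to\aL(\la)\to0$, which we must split. Lift $\eta_\la$ to a vector $\tilde\eta\in E$ of weight $\la$. No $\la+\alpha_i$ is a weight of $E$, since $-\alpha_i$ is not dominant. Hence $\tilde\eta$ generates a copy of $L(\la)$ in $\Qq\otimes E$, and $\UA\tilde\eta$ maps isomorphically onto $\aL(\la)$.
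\end{proof}

\subsection{Spin networks and $\A$-forms}

Let $\Sigma$ be a compact connected oriented surface with nonempty boundary. Fix a finite, possibly empty, set of marked points $z\in\partial\Sigma$, labelled by weights $\la_z\in X^+$. The skein module $\Sk(\Sigma)$ is spanned over $\Qq$ by graphs in $\Sigma$ with edges colored by modules and vertices colored by homomorphisms, which end at the marked points with colors $L(\la_z)$. The relations are isotopy and all linear relations of the pivotal category, applied inside a disc. Crossings are themselves morphisms, so after adjoining a root of $q$ this is the usual skein module of $\Sigma\times[0,1]$. Orientation-preserving diffeomorphisms which respect the labelled marked points act on $\Sk(\Sigma)$ through the mapping class group.

A {\em dissection} $\Gamma$ is a finite set of disjoint, properly embedded arcs which avoid the marked points and cut $\Sigma$ into discs. Erasing an arc which borders two different discs gives another dissection. Any two dissections are connected by such erasures, their inverses, and isotopies; this is the connectivity of ideal triangulations under flips \cite{Ha91}.

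The sides of arcs and the marked points on the boundary of a disc $v$ are its {\em slots}. They are cyclically ordered. A {\em coloring} $\ula$ assigns a dominant weight to each slot, so that $z$ receives $\la_z$ and the two sides of an arc receive dual weights. If the slots of $v$ receive $\la_1,\dots,\la_n$ in order, put $H_v(\ula)=H(L(\la_1)\otimes\dots\otimes L(\la_n))$. Different choices of a first slot are identified by $\rot$. So by Lemma~\ref{lem:rot}, $H_v(\ula)$ has a well-defined dual canonical basis.

Place a vertex in each disc, and join the two sides of each arc by $c_\la$. By \eqref{eq:flip} it does not matter which side comes first. This gives the standard isomorphism
\begin{equation}\label{eq:spin}
\bigoplus_{\ula}\ \bigotimes_vH_v(\ula)\ \xrightarrow{\ \sim\ }\ \Sk(\Sigma);
\end{equation}
see \cite{Ki11,Co23,BFR23}. Its inverse makes a graph transverse to the arcs and decomposes the tensor product of the strands crossing each arc into simple summands. Erasing an arc changes \eqref{eq:spin} by the map $\gl$ for the two adjacent discs.

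A {\em spin network} is the image under \eqref{eq:spin} of a product of dual canonical basis vectors. Let $\mathcal S_\Gamma$ be the set of spin networks. Write $s'<s$ if the coloring of $s'$ differs from that of $s$ and is below it in every slot. Each $s$ has finitely many predecessors. Let $x\mapsto\bar x$ be the anti-linear involution of $\Sk(\Sigma)$ fixing $\mathcal S_\Gamma$ pointwise, let $\mL$ be the $\Ai$-span of $\mathcal S_\Gamma$, and let $\mathcal B$ be the image of $\mathcal S_\Gamma$ in $\mL/q^{-1}\mL$. Proposition~\ref{prop:glue} immediately gives the following.

\begin{prop}\label{prop:crystal}
The bar involution, the lattice $\mL$ and the set $\mathcal B$ do not depend on $\Gamma$.
\end{prop}

To define an $\A$-form we view skeins as functions of a connection, as in quantum lattice gauge theory \cite{AGS95,BR95,BFK98,BFR23}. Choose a first slot in each disc. For each arc $e$ choose a first side and a finite saturated set $\La_e$. Put
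$$
T_\Gamma=\bigotimes_eD_{\La_e}\otimes\bigotimes_z\aL(\la_z).
$$
Each disc gives an action of $\UA$ on $T_\Gamma$ through its slots. Thus $T_\Gamma$ is a lattice for the quantum group of $G^V$, where $V$ is the set of discs. By Lemma~\ref{lem:D}(2) and \eqref{eq:spin}, the invariant forms $T_\Gamma\to\Qq$ are exactly the elements of $\Sk(\Sigma)$ whose colors on the first side of each $e$ lie in $\La_e$. Here tensor factors are permuted as plain vector spaces. Define
$$
\aSk(\Sigma)=\{x\in\Sk(\Sigma)\mid x(T_\Gamma)\subset\A\},
$$
where the $\La_e$ are large enough to contain the colors of $x$. Enlarging them does not change $x(T_\Gamma)$. We call the elements of $\aSk(\Sigma)$ {\em integral}.

\begin{prop}\label{prop:Aform}
The $\A$-module $\aSk(\Sigma)$ is independent of $\Gamma$ and of the choices made. It is stable under the bar involution.
\end{prop}

\begin{proof}
A change of first slots composes $x$ with $\kappa^{\pm1}$ in some slots, and these operators preserve $T_\Gamma$. A change of first side has no effect either, because the flip takes $D_\La$ onto $D_{\La^*}$ by \eqref{eq:flip}.

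Let $\Gamma'$ be obtained by erasing an arc $e$ between discs $v\ne v'$. Arrange that the first side of $e$ is the last slot of $v$, and that its other side is the first slot of $v'$. Then $T_\Gamma=T_{\Gamma'}\otimes D_{\La_e}$. Let $x$ and $x'$ be the forms on $T_\Gamma$ and $T_{\Gamma'}$ given by the same skein. The definition of $\gl$ says that
$$
x'(t)=x(t\otimes c)\qquad(t\in T_{\Gamma'}).
$$
By Lemma~\ref{lem:D}(3), the vectors $t\otimes c$ generate $T_\Gamma$ under the copy of $\UA$ attached to $v$. The form $x$ is invariant under this copy. Hence $x(T_\Gamma)=x'(T_{\Gamma'})$, which proves the independence.

We have $\bar x(t)=\ov{x(\Psi t)}$, where $\Psi$ is the product over the discs of the involutions from (a). It is the composite of the bar involution in every slot with coproducts of $\Theta$, and the latter preserve $T_\Gamma$ by (a). It remains to see that $\ov{\phantom{r}}\otimes\ov{\phantom{r}}$ preserves $D_\La$. The vector $\Theta\bar c_\la$ is invariant, and its component of biweight $(\la,-\la)$ is $\eta_\la\otimes\xi_{\la^*}$. So it equals $c_\la$. Therefore $\ov{(u\otimes1)c}=(\bar u\otimes1)\ov\Theta c\in D_\La$ for $u\in\UA$.
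\end{proof}

\begin{lem}\label{lem:tri}
\begin{enumerate}
\item For each $s\in\mathcal S_\Gamma$ there is an integral element $t_s\in s+\sum_{s'<s}Rs'$.
\item Let $x$ be integral, and let $\ula$ be maximal among the colorings occurring in $x$. Then the $\ula$-component of $x$ is an $\A$-linear combination of spin networks.
\end{enumerate}
Consequently, every family of integral elements which is unitriangular with respect to $\mathcal S_\Gamma$ is an $\A$-basis of $\aSk(\Sigma)$.
\end{lem}

\begin{proof}
For a coloring $\underline\mu$, let $T(\underline\mu)$ be the tensor product over all slots of the corresponding lattices $\aL(\mu)$. It has a Weyl filtration for $G^V$.

(1) Let $\ula$ be the coloring of $s$. Take $\La_e=\{\mu\in X^+\mid\mu\le\la_e\}$, where $\la_e$ is the color of the first side of $e$. By Lemma~\ref{lem:D}(1), $T(\ula)$ is a sublattice of $T_\Gamma$, and the quotient is filtered by the $T(\underline\mu)$ with $\underline\mu<\ula$. Lemma~\ref{lem:ext}, applied to $G^V$, extends $s:T(\ula)\to\A$ to an invariant form $t_s:T_\Gamma\to\A$. The coefficient of $s'$ in $t_s$ is the value of $t_s$ on a basis vector of some $T(\underline\mu)$. It lies in $R$ by Lemma~\ref{lem:D}(2).

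(2) The elements of $(\UA\otimes\UA)(\mathbf 1_\la\otimes1)c$ have nonzero components only at weights $\mu\ge\la$, and their $\la$-components exhaust $\aL(\la)\otimes\aL(\la^*)$. So each vector of $T(\ula)$ is the $\ula$-component of a vector of $T_\Gamma$ whose other components have larger colorings. These other components are killed by $x$. Hence the $\ula$-component of $x$ takes values in $\A$ on $T(\ula)$, which is the claim.

The last statement follows from (2) by repeatedly subtracting leading terms.
\end{proof}

\subsection{The canonical basis of a surface}

We can now prove the main result. Note that part (1) makes no reference to a dissection, by Propositions~\ref{prop:crystal} and~\ref{prop:Aform}.

\begin{thm}\label{th:CB}
\begin{enumerate}
\item For each $\beta\in\mathcal B$ there is a unique bar invariant element $b_\beta\in\aSk(\Sigma)\cap\mL$ whose image in $\mL/q^{-1}\mL$ is $\beta$.
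\item The set $\B(\Sigma)=\{b_\beta\}$ is a basis of $\Sk(\Sigma)$ over $\Qq$, of $\aSk(\Sigma)$ over $\A$, and of $\mL$ over $\Ai$.
\item Let $\Gamma$ be any dissection, and let $s\in\mathcal S_\Gamma$ represent $\beta$. Then
$$b_\beta\in s+\sum_{s'<s}\big(\Qq\cap q^{-1}\Z[[q^{-1}]]\big)\,s'.$$
\item The mapping class group of $\Sigma$ permutes $\B(\Sigma)$.
\end{enumerate}
\end{thm}

\begin{proof}
Fix $\Gamma$. We construct integral, bar invariant elements $b_s$ as in (3) by induction on $s$, following the usual Kazhdan--Lusztig procedure. Take $t_s$ from Lemma~\ref{lem:tri}(1). The element $\bar t_s-t_s$ is integral by Proposition~\ref{prop:Aform}, and it involves only spin networks $s'<s$. So Lemma~\ref{lem:tri}(2) gives
$$
\bar t_s-t_s=\sum_{s'<s}a_{s'}b_{s'},\qquad a_{s'}\in\A,\quad\bar a_{s'}=-a_{s'}.
$$
Write $a_{s'}=h_{s'}-\bar h_{s'}$ with $h_{s'}\in\A$. After adding $\sum h_{s'}b_{s'}$ to $t_s$, we may assume that $t_s$ is bar invariant.

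Now $t_s=s+\sum_{s'<s}r_{s'}b_{s'}$ with $r_{s'}\in R$. Each $r_{s'}$ is congruent modulo $q^{-1}\Z[[q^{-1}]]$ to a bar invariant element $k_{s'}\in\A$. The element $b_s=t_s-\sum k_{s'}b_{s'}$ has the required properties.

The $b_s$ satisfy (2), by unitriangularity and Lemma~\ref{lem:tri}. Suppose that $x\in q^{-1}\mL$ is integral and bar invariant. Its coefficients in the basis $\{b_s\}$ are bar invariant elements of $\A\cap q^{-1}\Ai=q^{-1}\Z[q^{-1}]$, so $x=0$. This proves the uniqueness in (1). Since $\Gamma$ was arbitrary, (3) follows.

A diffeomorphism carries the bar involution, $\mL$, $\mathcal B$ and the $\A$-form defined by $\Gamma$ to those defined by the image of $\Gamma$. It therefore preserves all four, and (4) follows from (1).
\end{proof}

We call $\B(\Sigma)$ the {\em canonical basis} of the skein module. For a disc one may take $\Gamma$ empty, and $\B(\Sigma)$ is then Lusztig's dual canonical basis.

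\begin{prop}
\begin{enumerate}
\item Let $e$ be a properly embedded arc avoiding the marked points, with a chosen side, and let $\La$ be saturated. The span of the graphs which cross $e$ in one strand, with color in $\La$, has a basis contained in $\B(\Sigma)$.
\item Assume there are no marked points. Let $\gamma$ be an oriented simple closed curve such that every component of $\Sigma\setminus\gamma$ meets $\partial\Sigma$. Then $\gamma$, colored by any $L(\la)$, belongs to $\B(\Sigma)$.
\end{enumerate}
\end{prop}

\begin{proof}
For (1), apply Theorem~\ref{th:CB}(3) to a dissection containing $e$. For (2), the hypothesis lets us choose a dissection whose arcs meet $\gamma$ in exactly one point. The colored curve is then a spin network. It is integral, since its values on $T_\Gamma$ are traces of endomorphisms of $\aL(\la)$. Now use Theorem~\ref{th:CB}(1).
\end{proof}

\begin{rem}
Let $G=SL_2$, and let $\Sigma$ be a pair of pants with boundary curves $x,y,w$, cut into two discs by three arcs. Give the color $2$ to the arc meeting $x$ and $y$, and the color $1$ to the other two. The resulting spin network is $xy+(q+q^{-1})^{-1}w$, which is not integral. The corresponding canonical basis element is $xy$.
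\end{rem}

\subsection{Relation to character varieties and webs}

From now on there are no marked points. Consider a graph with one vertex $f_v$ in each disc, which crosses each arc $e$ in one strand. Let this strand be colored by an arbitrary module $M_e$, with coevaluation vector $c_{M_e}$. Elements $u_e\in\UA$ commute with the projections of $M_e$ to its simple summands. Hence the value of the graph on $\bigotimes_e(u_e\otimes1)c\in T_\Gamma$ is
\begin{equation}\label{eq:value}
\Big(\bigotimes_vf_v\Big)\Big(\bigotimes_e(u_e\otimes1)c_{M_e}\Big).
\end{equation}

Fix $d\geq 1$ with $d(X,X)\subset\Z$. After $q^{1/d}$ is adjoined, the braiding makes $\Sk(\Sigma)$ an algebra under stacking.

\begin{prop}
\begin{enumerate}
\item The structure constants of the skein algebra in the basis $\B(\Sigma)$ lie in $\Z[q^{\pm1/d}]$.
\item At $q=1$, the set $\B(\Sigma)$ gives a basis of $\C[\Hom(\pi_1\Sigma,G)]^G$. Up to signs, this basis is independent of choices and is permuted by the mapping class group. No signs occur if $\langle2\rho^\vee,X\rangle\subset2\Z$, for instance if $G$ is adjoint.
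\end{enumerate}
\end{prop}

\begin{proof}
(1) Draw the product of two spin networks with parallel strands across the arcs, and apply \eqref{eq:value} with $M_e=L(\la_e)\otimes L(\mu_e)$. Then $u_e$ acts through $\Delta(u_e)$. The form in each disc is the tensor product of the two given forms, composed with a braid which does not depend on the colors. Each crossing is a composite of the flip, $\Theta^{\pm1}$, and the operator $q^{\pm(\zeta,\zeta')}$ on vectors of biweight $(\zeta,\zeta')$. It follows that for any skeins $x,y$ and any $t\in T_\Gamma$,
$$
(xy)(t)=\sum_ja_j\,x(t_j')\,y(t_j''),\qquad a_j\in\Z[q^{\pm1/d}],\quad t_j',t_j''\in T_\Gamma.
$$
So a product of integral elements lies in $\Z[q^{\pm1/d}]\otimes_\A\aSk(\Sigma)$.

(2) At $q=1$, the lattice $D_\La$ maps onto $\bigoplus_{\la\in\La}\End V(\la)$, where $V(\la)$ is the simple $G$-module. This map is bijective by Lemma~\ref{lem:D}(1). An integral skein $x$ therefore gives the function $(g_e)\mapsto x\big(\bigotimes_e(g_e\otimes1)c\big)$ in
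$$\C[G^{\Gamma}]^{G^V}=\C[\Hom(\pi_1\Sigma,G)]^G.$$
The leading Peter--Weyl component of $b_s$ is the specialization of $s$ on $T(\ula)$. These specializations form a basis of the invariant forms on $\C\otimes_\A T(\ula)$, so we obtain a basis. Erasing $e$ corresponds to setting $g_e=1$, which does not change the function on the character variety. A change of first slots or sides inserts $\kappa$, which at $q=1$ is the central sign $(-1)^{\langle2\rho^\vee,\,\cdot\,\rangle}$. In each slot the colors of $b_s$ lie in one coset of the root lattice, so this multiplies $b_s$ by $\pm1$. Under the stated condition on $X$ we have $\kappa=1$ at $q=1$.
\end{proof}

Now let $G=SL_n$. Let $\mathcal F$ be the $\A$-linear category whose objects are tensor products of the fundamental lattices $\aL(\varpi_k)$, with all $\UA$-homomorphisms. The $\varpi_k$ are minuscule, so the vectors $c_{\varpi_k}$ are integral and $\mathcal F$ is pivotal over $\A$. Up to sign conventions, it is the category of $SL_n$-webs \cite{CKM14,El15}. Let $\Web(\Sigma)$ be the $\A$-module spanned by $\mathcal F$-colored graphs in $\Sigma$, modulo isotopy and the relations of $\mathcal F$ inside discs. The definition does not rule out torsion. We determine this module by combining Theorem~\ref{th:CB} with a standard argument on tilting modules; cf. \cite{Ri91}.

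\begin{thm}\label{th:web}
The natural map $\Web(\Sigma)\to\Sk(\Sigma)$ is injective, with image $\aSk(\Sigma)$. Thus $\Web(\Sigma)$ is a free $\A$-module with a basis permuted by the mapping class group.
\end{thm}

\begin{proof}
The image is integral by \eqref{eq:value}. An object $W$ of $\mathcal F$ has a highest weight $\la$. By (b) it contains $\aL(\la)$, and the quotient has a Weyl filtration with highest weights $<\la$. Objects with the same highest weight differ only in the order of their factors, so they are isomorphic by a rescaled braiding. Fix one such object $W_\la$ for each $\la$.

Suppose that a lattice $Q$ has a Weyl filtration with highest weights $\mu_1,\dots,\mu_r$, starting from the submodule $\aL(\mu_1)$. We claim that $Q$ embeds in $\bigoplus_iW_{\mu_i}$ so that the cokernel has a Weyl filtration. Apply Lemma~\ref{lem:ext} after tensoring with the dual of $W_{\mu_1}$. It extends the inclusion $\aL(\mu_1)\to W_{\mu_1}$ to $Q$. Combine this map with the embedding of $Q/\aL(\mu_1)$ given by induction. The snake lemma then proves the claim.

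Next let $W_1,\dots,W_m$ be objects of $\mathcal F$, with top sublattices $L_j=\aL(\la_j)$. By the claim, $W_j/L_j$ embeds in a direct sum $W_j'$ of objects of highest weights $<\la_j$. Let $f:W_1\otimes\dots\otimes W_m\to\A$ be an invariant form vanishing on $L_1\otimes\dots\otimes L_m$. Then
\begin{equation}\label{eq:lower}
\text{$f$ is a sum of $\A$-valued invariant forms, each factoring through some $W_j\to W_j'$.}
\end{equation}
Indeed, suppose that $f$ vanishes on $L_1\otimes\dots\otimes L_j\otimes W_{j+1}\otimes\dots\otimes W_m$. It induces a form on
$$
L_1\otimes\dots\otimes L_{j-1}\otimes(W_j/L_j)\otimes W_{j+1}\otimes\dots\otimes W_m,
$$
which extends to $W_1\otimes\dots\otimes W_j'\otimes\dots\otimes W_m$ by Lemma~\ref{lem:ext}. Subtracting the pullback of this extension gives the same vanishing with $j-1$ in place of $j$. Descending from $j=m$ to $j=0$ proves \eqref{eq:lower}.

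Fix $\Gamma$. Every web equals one which crosses each arc $e$ in a single strand $W_{\la_e}$ and has one vertex in each disc. We call $\ula$ its coloring. If the form at some vertex vanishes on the product of the top sublattices, we apply \eqref{eq:lower} and slide the maps $W_j\to W_j'$ across the arcs. This expresses the web through webs of smaller colorings.

For each spin network $s$, use Lemma~\ref{lem:ext} to extend its vertex forms from the top sublattices to the corresponding objects of $\mathcal F$, and let $w_s$ be the resulting web. By the previous paragraph and induction on colorings, the $w_s$ span $\Web(\Sigma)$. The component of $c_{W_\la}$ in $L(\la)\otimes L(\la^*)$ is $c_\la$, as one sees in biweight $(\la,-\la)$. So the image of $w_s$ is $s$ plus lower terms. By Lemma~\ref{lem:tri} these images form an $\A$-basis of $\aSk(\Sigma)$. A spanning set thus maps to a basis, and the theorem follows.
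\end{proof}

\begin{rem}
Three questions are not settled here. The first is the case of closed surfaces, which admit no dissection. The second concerns the index set. The conjecture of \cite{GS15} also predicts a parametrization by tropical points, and we have not compared the action of the mapping class group on those points with its action on $\mathcal B$. In type $A$, the crystal associator appearing in Proposition~\ref{prop:glue} is known to be the octahedron recurrence \cite{HK06}. The third is whether, in simply-laced type and with suitable signs, the structure constants of $\B(\Sigma)$ are positive; compare \cite{Th14} for $SL_2$ and \cite{FH26} for tensor products.
\end{rem}

\end{document}
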